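\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{numlemma}{Numerical Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\LD}{L_{\rm D}}
\DeclareMathOperator{\tr}{tr}

\title[The Sarnak--Str\"ombergsson conjecture in dimension four]
{The $D_4$ lattice minimizes the theta function among 4D lattices
for all $\alpha>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11H55, 11E45, 52C17, 58J52}
\keywords{Theta function, Epstein zeta function, height of flat tori,
$D_4$ lattice, Selling parameters}

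\begin{document}
\begin{abstract}
Among four-dimensional lattices of covolume one, the rescaled root
lattice $D_4$ is the only minimizer, up to congruence, of the theta
function at each positive value of the parameter. It is therefore the
only minimizer of the Epstein zeta function at each $s>0$ and of the
height of the flat torus. This settles the four-dimensional case of
the conjecture of Sarnak and Str\"ombergsson (\cite{SS}).
\end{abstract}
\maketitle

\section{Introduction}
Write $|L|$ for the covolume of a lattice $L$ in its linear span and
$L^*$ for its dual. For $L\subset\R^4$ of full rank, put
\[
 \theta_L(\alpha)=\sum_{v\in L}e^{-\pi\alpha|v|^2}\quad(\alpha>0),
 \qquad
 \zeta_L(s)=\sum_{v\in L\setminus\{0\}}|v|^{-2s}\quad(s>2).
\]
The Epstein zeta function $\zeta_L$ extends meromorphically to the
plane. When $|L|=1$, Poisson summation gives
\begin{equation}\label{eq:poisson}
 \theta_L(\alpha)=\alpha^{-2}\theta_{L^*}(1/\alpha).
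\end{equation}
The reference lattice is
\[
 \LD=2^{-1/4}D_4,\qquad
 D_4=\{v\in\Z^4:v_1+v_2+v_3+v_4\text{ is even}\}.
\]
It has covolume one and squared minimum $\sqrt2$, and it is congruent
to its dual.

\begin{theorem}\label{thm:main}
Let $0<\alpha<\infty$. Over the lattices $L\subset\R^4$ with $|L|=1$,
\begin{equation}\label{eq:minimizers}
 \min_{|L|=1}\theta_L(\alpha)=\theta_{\LD}(\alpha),\qquad
 \operatorname*{argmin}_{|L|=1}\theta_L(\alpha)=\{O\LD:O\in O(4)\}.
\end{equation}
\end{theorem}

If $o(n)$ denotes the sum of the odd divisors of $n$, the minimum
is~\cite[Chap.~4]{CS}
\begin{equation}\label{eq:value}
 \theta_{\LD}(\alpha)=1+24\sum_{n\ge1}o(n)e^{-\sqrt2\pi\alpha n}.
\end{equation}

\begin{corollary}\label{cor:zeta}
Let $L\subset\R^4$ have covolume one and not be congruent to $\LD$.
\begin{enumerate}
\item The entire function $\zeta_L-\zeta_{\LD}$ is positive on
$(0,\infty)$.
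\item The height $-\log\det'(-\nabla^2)$ of $\R^4/L$ is larger than
that of $\R^4/\LD$.
\item $\sum_{v\in L\setminus\{0\}}p(|v|^2)\ge
\sum_{v\in\LD\setminus\{0\}}p(|v|^2)$ for every completely monotone
function $p$ on $(0,\infty)$.
\end{enumerate}
\end{corollary}

Sarnak and Str\"ombergsson~\cite{SS} showed that $D_4$, $E_8$ and the
Leech lattice are strict local minima of the Epstein zeta function for
every $s>0$, and conjectured that these minima are global. The problem
for the height goes back to Chiu~\cite{Chiu}. Coulangeon explained the
local result by spherical designs~\cite{Cou}, and Coulangeon and
Sch\"urmann extended it to periodic sets~\cite{CoS}.

In dimension two, Montgomery proved that the hexagonal lattice
minimizes the theta function for all $\alpha$~\cite{Mon}. Dimension
three is the subject of a recent preprint of Luo and Wei~\cite{LW},
which we do not use. Cohn, Kumar, Miller, Radchenko and Viazovska
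settled dimensions $8$ and $24$, even among all point
configurations~\cite{CKMRV}. They use a linear programming bound, and
computations indicate that this bound is not sharp in dimension four.

For $D_4$ there is numerical evidence due to Cohn, Kumar and
Sch\"urmann~\cite{CKS}. The limiting problem $\alpha\to\infty$ is the
lattice packing problem, solved by Korkine and Zolotareff~\cite{KZ}.
Recently Liu proved that $D_4$ is the best four-dimensional lattice
quantizer~\cite{Liu}, and Novaga and Song proved that its Voronoi cell
has the least surface area among convex lattice tiles of equal
volume~\cite{NS}. Theorem~\ref{thm:main} concerns lattices only. We
make no claim about other configurations.

The comparison scheme has parallels in Luo's solution of the Graf--Luschgy
conjecture~\cite{Luo}. There a lattice is written in Selling
coordinates and measured against the form whose conorms are all equal.
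The determinant is handled by the arithmetic--geometric mean
inequality, and the functional is replaced by a lower bound that is
exact at the reference lattice over a whole range of exponents. We
likewise use Selling coordinates and the form with equal conorms,
on a two-dimensional quotient of the lattice. Passing
to a densest sublattice and its quotient is modelled on the
inequalities of Mordell~\cite{Mor} and Rankin~\cite{Ran}. The isotropy
of an extremal lattice is the usual first-order condition
(compare~\cite{SS,Cou,RS}). We also minimize over $\alpha$, which
determines the constant in that condition. No computer search is
needed.

\paragraph{Outline of the proof.}
\begin{enumerate}
\item \emph{Layers over a densest plane.}
Section~\ref{sec:geometry} minimizes
$\alpha(\theta_L(\alpha)-\theta_{\LD}(\alpha))$ over $L$ and $\alpha$
together. A minimizer is cut into layers parallel to a densest plane
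sublattice. With $T=\sqrt2\pi\alpha$ and $q=e^{-T}$, the plane
contributes at least $1+6qe^{T(1-y)}$ to the theta function, where
$y\le1$ is its covolume relative to the hexagonal planes of $D_4$. By
isotropy, the other layers contribute $18q\kappa y$ to leading order.
Here $\kappa=(1-\eps^2)^{-1/2}$, and $\eps$ is the distortion of the
quotient from the hexagonal shape. Since $T>3$, the sum of these two
terms is least at $y=\kappa=1$. An exact identity isolates the
remainder.

\item \emph{Comparison for $\eps\ge1/5$.}
Section~\ref{sec:large} bounds the remainder term by term in Selling
coordinates and excludes this range.

\item \emph{Comparison for $\eps\le1/5$.}
Section~\ref{sec:small} sums the remainder over orbits of the
hexagonal rotation, on which the first-order terms cancel. The
resulting bound is exact at $D_4$ and gives the equality case.

\item \emph{Numerical bounds.}
Section~\ref{sec:appendix} proves the elementary estimates used in the
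two comparisons.
\end{enumerate}

\section{Selling coordinates and the layer identity}\label{sec:geometry}

This section reduces Theorem~\ref{thm:main} to the study of one
extremal lattice and derives the inequality~\eqref{eq:master} for it.
We use three classical theorems.
\begin{itemize}
\item[(R)] Every lattice $\Lambda\subset\R^4$ has a sublattice $M$ of
rank two with $|M|^2\le\frac32|\Lambda|$ (Rankin~\cite{Ran}).
\item[(M)] Among planar lattices $M$ of any fixed covolume, the
hexagonal lattice is the only minimizer of $\sum_{w\in M}e^{-|w|^2}$,
up to congruence (Montgomery~\cite[Theorem~1]{Mon}).
\item[(G)] Every lattice $N$ of rank three has a nonzero vector of
squared length at most $2^{1/3}|N|^{2/3}$ (Gauss,
see~\cite[Chap.~1]{CS}). Applied to $N^*$, this gives a sublattice
$M'\subset N$ of rank two with $|M'|^3\le\sqrt2\,|N|^2$.
\end{itemize}

For $|L|=1$ and $\alpha>0$, put
$\delta(L,\alpha)=\alpha(\theta_L(\alpha)-\theta_{\LD}(\alpha))$. Set
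$\Lambda=\sqrt{\pi\alpha}\,L$ and
\[
 \Theta=\sum_{v\in\Lambda}e^{-|v|^2},\qquad
 E=\sum_{v\in\Lambda}|v|^2e^{-|v|^2}.
\]
Let $\Theta_0$ and $E_0$ be the same sums for
$\Lambda_0=\sqrt{\pi\alpha}\,\LD$, and let $\Delta=\Theta-\Theta_0$.

\begin{lemma}[Minimizing pairs]\label{lem:pair}
The function $\delta$ attains its infimum, and
$\delta(L,\alpha)=\delta(L^*,1/\alpha)$. At every minimizing pair,
\begin{equation}\label{eq:stationary}
 \Delta\le0,\qquad E=E_0+\Delta,\qquad
 \sum_{v\in\Lambda}e^{-|v|^2}vv^T=\frac E4\,\mathrm{Id}_4 .
\end{equation}
\end{lemma}

\begin{proof}
The symmetry follows from~\eqref{eq:poisson}. The infimum is at most
zero, and if it is zero it is attained at $\LD$. Otherwise take a
minimizing sequence with $\alpha\ge1$ and $\delta<0$. Since
\[
 \delta(L,\alpha)\ge-\alpha(\theta_{\LD}(\alpha)-1)\longrightarrow0
 \qquad(\alpha\to\infty),
\]
the values of $\alpha$ are bounded. For nonzero $v\in L$ we have
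$1+2e^{-\pi\alpha|v|^2}\le\theta_{\LD}(1)<2$, so the minima of the
lattices are bounded below. Mahler's compactness theorem gives a
minimizing pair.

At such a pair $0=\partial_\alpha\delta=\Delta-(E-E_0)$.
Differentiating along $e^{tA}L$ gives
$\sum_v e^{-|v|^2}v^TAv=0$ for every symmetric matrix $A$ of trace
zero. This proves the last identity.
\end{proof}

Fix a minimizing pair with $\alpha\ge1$, and write
\[
 T=\sqrt2\pi\alpha\ge T_0=\sqrt2\pi,\qquad
 S=\tfrac23T\ge S_0=\tfrac23T_0,\qquad q=e^{-T}.
\]
Then $|\Lambda|=T^2/2$ and $e^{-3S}=q^2$. Let $M\subset\Lambda$ be a
sublattice of rank two and least covolume. It is primitive. Let $K$ be
the orthogonal projection of $\Lambda$ onto $M^\perp$. By (R),
\begin{equation}\label{eq:y}
 |M|=\tfrac{\sqrt3}2Ty,\qquad |K|=\tfrac{\sqrt3}2\,\frac Sy,
 \qquad 0<y\le1 .
\end{equation}
Put $d=T(1-y)$. We will use $y\ge1-0.226d$ and $T/y\ge T+d$.

Choose an obtuse superbase $b_1+b_2+b_3=0$ of $K$. Its conorms are
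$\rho_1=-b_2\cdot b_3$ and the two cyclic analogues, and we label them
so that $0\le\rho_1\le\rho_2\le\rho_3$. For $k=\sum n_ib_i$, let
$(N_1,N_2,N_3)=(n_2-n_3,n_3-n_1,n_1-n_2)$. The Euclidean form and the
reference form with equal conorms are
\[
 |k|^2=\sum_i\rho_iN_i^2,\qquad B(k)=\tfrac12\sum_iN_i^2 .
\]
We call $B(k)$ the \emph{level} of $k$. It is congruent to
$(n_1+n_2+n_3)^2$ modulo $3$. The number $r(n)$ of vectors of level
$n\ge1$ is at most $6n$, and
\begin{equation}\label{eq:hex}
 h(t)=\sum_{k\in K}e^{-tB(k)}
 =1+6e^{-t}+6e^{-3t}+6e^{-4t}+12e^{-7t}+6e^{-9t}+6e^{-12t}
   +12e^{-13t}+\cdots,
\end{equation}
where the omitted levels are at least $16$. The vectors of levels $1$,
$3$ and $4$ are $\pm b_i$, $b_i-b_j$ and $\pm2b_i$. Let $\tau$ be the
linear map that permutes $b_1,b_2,b_3$ cyclically. An \emph{orbit} is
a set $\{\pm k_1,\pm k_2,\pm k_3\}$ with $k_i=\tau^{i-1}k\ne0$.

Write the eigenvalues of $|k|^2$ relative to $B$ as $\sigma(1\pm\eps)$,
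with $0\le\eps<1$. Put $\kappa=(1-\eps^2)^{-1/2}$, and let $m$ be the
squared minimum of $K$.

\begin{lemma}[The quotient form]\label{lem:quotient}
Let $\tr B$ be the trace of $B$ in the Euclidean metric. Then
\begin{equation}\label{eq:trace}
 \sigma=\frac{\kappa S}y\ge S,\qquad
 \rho_1+\rho_2+\rho_3=\frac{\kappa T}y,\qquad
 \tr B=\frac{3\kappa y}T .
\end{equation}
On an orbit of level $n$ one has $|k_i|^2=n\sigma(1+\eta_i)$, where
\begin{equation}\label{eq:eta}
 |\eta_i|\le\eps,\qquad \sum_i\eta_i=0,\qquad
 \sum_i\eta_i^2=\tfrac32\eps^2 .
\end{equation}
Finally,
\begin{equation}\label{eq:m}
 m\ge0.612\,(T-d),\qquad \rho_2\ge\tfrac12m,\qquad
 |k|^2\ge\tfrac23mB(k).
\end{equation}
\end{lemma}

\begin{proof}
The covolume of $K$ in the metric $B$ is $\sqrt3/2$. Hence
\eqref{eq:y} gives $\sigma^2(1-\eps^2)=(S/y)^2$, and
$\tr B=2\kappa^2/\sigma=3\kappa y/T$. In the metric $B$, the map $\tau$
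is a rotation through $2\pi/3$. Thus $\eta_i=\eps\cos(\phi+4\pi i/3)$
for some $\phi$, which proves~\eqref{eq:eta}. At level one this gives
$3\sigma=\sum|b_i|^2=2\sum\rho_i$.

Adjoin to $M$ a lift of a shortest vector of $K$. The resulting
lattice has covolume $|M|\sqrt m$. By (G) and the minimality of $|M|$,
we have $|M|^3\le\sqrt2\,|M|^2m$. Therefore $m\ge\sqrt{3/8}\,Ty$.
Also $m\le|b_3|^2=\rho_1+\rho_2$. Since $N_2^2+N_3^2\ge\frac23B(k)$,
\[
 |k|^2\ge2\rho_1B(k)+(\rho_2-\rho_1)(N_2^2+N_3^2)
 \ge\tfrac23(\rho_1+\rho_2)B(k).\qedhere
\]
\end{proof}

The points of $\Lambda$ above $k\in K$ form a coset $k+c(k)+M$, where
$c:K\to\operatorname{span}(M)/M$ is a homomorphism. Write the mass of
this layer as
\[
 \sum_{v\in k+c(k)+M}e^{-|v|^2}=We^{-|k|^2}f(k),\qquad
 W=\sum_{w\in M}e^{-|w|^2}.
\]
Let $\xi\in M^*$ be random, with probabilities proportional to
$e^{-\pi^2|\xi|^2}$. Poisson summation gives
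\begin{equation}\label{eq:f}
 f(k)=\mathbb E\,\chi(k),\qquad \chi(k)=e^{2\pi i\,\xi\cdot c(k)} .
\end{equation}
In particular $f$ is even, $0<f\le1$, and $f(k)=1$ exactly when
$c(k)=0$.

\begin{lemma}[The reference layers]\label{lem:reference}
The lattice $\Lambda_0$ has a decomposition of this kind in which $M$
is hexagonal, $y=1$, $\eps=0$, and $c(b_1)=c(b_2)=c(b_3)$ is a deep
hole of $M$. In it, $W=W_0:=h(T)$. The weight $f(k)$ equals one when
$3\mid B(k)$ and takes a single value on all other $k$.
\end{lemma}

\begin{proof}
In $D_4$, take the plane sublattice generated by $e_1-e_2$ and
$e_2-e_3$. The vectors $e_1+e_4$, $e_1-e_4$ and $-e_2-e_3$ complete it
to a generating set. Their components orthogonal to the plane have
squared length $4/3$ and sum zero. Their components in the plane all
equal the deep hole $(2,-1,-1,0)/3$, which has order three. Thus
$c(k)=(n_1+n_2+n_3)c(b_1)$. Rescaling gives the statement.
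\end{proof}

Define $\lambda(t)$ by
\begin{equation}\label{eq:lambda}
 \sum_{3\nmid B(k)}\bigl(B(k)-1-\lambda(t)\bigr)e^{-tB(k)}=0 .
\end{equation}
It is a weighted mean of $B-1$, and its derivative is minus the
corresponding variance. So it is positive and decreasing. Put
$\lambda=\lambda(S)$, $\mu=3E_0/(4T)$, and
\[
 \Psi=\sum_{k\ne0}\bigl(B(k)-1-\lambda\bigr)e^{-|k|^2}f(k),\qquad
 \Psi_0=\sum_{k\ne0,\ 3\mid B(k)}\bigl(B(k)-1-\lambda\bigr)e^{-SB(k)} .
\]
By Lemma~\ref{lem:reference} and~\eqref{eq:lambda}, $\Psi_0$ is the
value of $\Psi$ for $\Lambda_0$.

\begin{proposition}[Layer identity]\label{prop:identity}
One has
\begin{equation}\label{eq:identity}
 \Bigl(1+\lambda-\frac{\tr B}4\Bigr)|\Delta|
 +(1+\lambda-\Psi)(W-W_0)+\mu(\kappa y-1)=W_0(\Psi-\Psi_0).
\end{equation}
\end{proposition}

\begin{proof}
Extend $B$ to $\R^4$ by projection onto $M^\perp$, and pair it with the
matrix identity in~\eqref{eq:stationary}. This gives
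\[
 \frac E4\tr B=W\sum_{k\ne0}B(k)e^{-|k|^2}f(k)
 =(1+\lambda)(\Theta-W)+W\Psi .
\]
The matrix identity also holds for $\Lambda_0$, whose symmetry group
acts irreducibly. Hence $\mu=(1+\lambda)(\Theta_0-W_0)+W_0\Psi_0$.
By~\eqref{eq:stationary} and~\eqref{eq:trace},
$\frac E4\tr B=\mu\kappa y+\frac\Delta4\tr B$. Subtract the two
equations and use $\Delta\le0$.
\end{proof}

\begin{lemma}\label{lem:master}
One has $0\le d\le1.4$ and
\begin{equation}\label{eq:crude}
 \Psi\le(2-\lambda)\bigl(2e^{-|b_2-b_3|^2}+4e^{-1.918T}\bigr)
        +0.05\,qe^{2.86d}<0.09 .
\end{equation}
Moreover,
\begin{equation}\label{eq:master}
 \tfrac12|\Delta|+q\bigl[5.46(e^d-1)-4.16d+18y(\kappa-1)\bigr]
 \le W_0(\Psi-\Psi_0).
\end{equation}
\end{lemma}

\begin{proof}
By (M), $W\ge h(T-d)$. Therefore
\[
 W-W_0\ge6q(e^d-1),\qquad
 1+6qe^d\le W\le\Theta\le\Theta_0\le1+24.3q,
\]
where the last bound is in Numerical Lemma~\ref{num:reference}. It
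follows that $d\le\log4.05<1.4$. Then~\eqref{eq:m} gives $m\ge1.862$
and $\tr B\le3/m<2$.

The terms of level one in $\Psi$ are negative. The three pairs of
level three have squared lengths
\begin{equation}\label{eq:three}
 \frac{\kappa T}y+3\rho_i,\qquad i=1,2,3,
\end{equation}
where $i=1$ corresponds to $b_2-b_3$. For $i=2,3$ this is at least
$T+d+\frac32m\ge1.918T$. At level four use $|2b_i|^2\ge4m$, and at
higher levels use~\eqref{eq:m}. Numerical Lemma~\ref{num:large}(a)
bounds the contribution of these levels by $0.05qe^{2.86d}$. This
proves the first inequality in~\eqref{eq:crude}. Its right side is at
most $(4+0.14+2.75)q<0.09$.

Numerical Lemma~\ref{num:reference} also gives
\[
 \mu(\kappa y-1)=\mu y(\kappa-1)-\frac{\mu d}T
 \ge18qy(\kappa-1)-4.16qd .
\]
Insert these bounds in~\eqref{eq:identity}, using $0.91\cdot6=5.46$.
\end{proof}

\section{Comparison for large distortion}\label{sec:large}

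When the quotient is far from hexagonal, the term $18y(\kappa-1)$
in~\eqref{eq:master} outweighs the remainder. Only the shortest pair
of level three needs an estimate that depends on $\eps$.

\begin{proposition}\label{prop:large}
At a minimizing pair with $\alpha\ge1$, one has $\eps<1/5$.
\end{proposition}

\begin{proof}
Suppose that $\eps\ge1/5$. Put
\[
 g(t)=2\sqrt{\frac{1-t}{1+t}},\qquad
 \eps'=\min\{\eps,\tfrac12\},\qquad u=e^{-(g(\eps')-1)T_0}.
\]
We have $|b_2-b_3|^2\ge3\sigma(1-\eps)=g(\eps)T/y$. If $\eps>1/2$,
then~\eqref{eq:three} gives instead
$|b_2-b_3|^2\ge\kappa T/y\ge g(1/2)T/y$. Since $g(\eps')>1$, in both
cases
\[
 e^{-|b_2-b_3|^2}\le e^{-g(\eps')T-d}\le que^{-d}\le quy .
\]
The last step uses $e^{-d}\le1-0.226d$ on $[0,1.4]$. Now
$\Psi_0\ge6(2-\lambda)q^2$, so~\eqref{eq:crude} and Numerical
Lemma~\ref{num:large}(b) give
\[
 \Psi-\Psi_0\le q\bigl(4uy+0.003+0.05e^{2.86d}\bigr).
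\]
Substitute this in~\eqref{eq:master} and use $W_0\le1.071$. By
Numerical Lemma~\ref{num:large}(c),
\[
 5.46(e^d-1)-4.16d+y\bigl[18(\kappa-1)-4.284u\bigr]
 \le0.057+0.95(e^d-1).
\]
The square bracket is at least $0.08$. For $\eps\le1/2$ this is
Numerical Lemma~\ref{num:large}(d). For $\eps>1/2$ it follows because
$\kappa$ increases and $u$ is constant. As $0.08y\ge0.08-0.02d$, we
obtain
\[
 4.51(e^d-1)-4.18d+0.023\le0 ,
\]
which is impossible for $d\ge0$.
\end{proof}

\section{Comparison for small distortion}\label{sec:small}

Near the reference lattice we need a bound for $\Psi$ that is exact at
$\Lambda_0$. The layers of level three measure how far the shifts
$c(b_i)$ are from being equal. Their deficit
\[
 \omega=\sum_{i<j}\bigl(1-f(b_i-b_j)\bigr)\ge0
\]
controls the weights of all other layers.

\begin{proposition}\label{prop:small}
At a minimizing pair with $\alpha\ge1$ and $\eps\le1/5$, the lattice
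$\Lambda$ is congruent to $\Lambda_0$.
\end{proposition}

Put $\ell_1=0$, $\ell_4=1$, and $\ell_n=\sqrt n$ for $n\ge7$.

\begin{lemma}[Weights on an orbit]\label{lem:orbit}
Let $\{\pm k_1,\pm k_2,\pm k_3\}$ be an orbit of level $n$, with
$3\nmid n$. Let $\bar f$ be the mean of the $f(k_i)$. Then
\[
 \Bigl|\sum_if(k_i)-\sum_if(b_i)\Bigr|\le2.6\,\ell_n^2\,\omega,
 \qquad
 \Bigl(\sum_i(f(k_i)-\bar f)^2\Bigr)^{1/2}
 \le(0.82+1.42\,\ell_n)\sqrt\omega .
\]
\end{lemma}

\begin{proof}
Choose the sign of $k_1$ so that its coordinates sum to $1$ modulo
$3$. Each $k_1-b_i$ then lies in the hexagonal sublattice generated by
the vectors of level three. The mean of the three numbers
$B(k_1-b_i)$ is $n+1$. After a cyclic relabelling of the orbit, we may
thus write $k_1=b_1+j$ with $B(j)\le n+1$. There are adjacent vectors
$e,e'$ of level three and integers $a,a'\ge0$ with $j=ae+a'e'$. The
integer $\ell=a+a'$ satisfies
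\[
 \tfrac94\ell^2\le3(a^2+aa'+a'^2)=B(j)\le n+1,
\]
so $\ell\le\ell_n$.

For the character $\chi$ in~\eqref{eq:f}, put
\[
 z_i=\chi(b_i),\qquad w_i=\chi(\tau^{i-1}j),\qquad
 z_*=\tfrac13\sum_iz_i,\qquad \Omega=\tfrac12\sum_{i<l}|z_i-z_l|^2 .
\]
Then $\chi(k_i)=z_iw_i$, $w_1w_2w_3=1$, and $\mathbb E\,\Omega=\omega$.
In the Euclidean norm of $\mathbb C^3$,
\[
 \|z-z_*\|=\sqrt{2\Omega/3},\qquad \|w-1\|\le\ell\sqrt{2\Omega}.
\]
The second bound is an equality when $j$ has level three. In general
it follows from $|xx'-1|\le|x-1|+|x'-1|$ for complex numbers of modulus
one. Hence
\[
 \|(z_iw_i-z_*)_i\|\le\bigl(\sqrt{2/3}+\sqrt2\,\ell\bigr)\sqrt\Omega .
\]
Take expectations. Since the mean $\bar f$ minimizes the sum of squared
deviations, this proves the second assertion.

For the first assertion, observe that
\[
 \operatorname{Re}\sum_i(w_i-1)=-\tfrac12\|w-1\|^2,\qquad
 \Bigl|\operatorname{Im}\sum_iw_i\Bigr|
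 =\tfrac12\prod_i|w_i-1|\le\tfrac12\|w-1\|^2 .
\]
Consequently
\[
 \begin{aligned}
 \Bigl|\sum_iz_iw_i-\sum_iz_i\Bigr|
 &=\Bigl|\sum_i(z_i-z_*)(w_i-1)+z_*\sum_i(w_i-1)\Bigr|\\
 &\le\Bigl(\tfrac2{\sqrt3}\,\ell+\sqrt2\,\ell^2\Bigr)\Omega
 \le2.6\,\ell^2\,\Omega .
 \end{aligned}
\]
Take expectations again.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Use $\kappa-1\ge\eps^2/2$, $y\ge1-0.226d$ and $\eps\le1/5$
in~\eqref{eq:master}. This gives
\begin{equation}\label{eq:master-small}
 \tfrac12|\Delta|+q(1.2d+9\eps^2)\le W_0(\Psi-\Psi_0).
\end{equation}
The function $(e^x-1-x)/x^2$ is increasing. By~\eqref{eq:eta}, on an
orbit of level $n$ we therefore have
\[
 0\le e^{-n\sigma}\sum_i(e^{-n\sigma\eta_i}-1)
 \le\tfrac{75}2\eps^2\varphi(n\sigma),\qquad
 \varphi(t)=e^{-t}\bigl(e^{t/5}-1-t/5\bigr).
\]
There are $r(n)/6$ orbits of level $n$. Numerical
Lemma~\ref{num:small}(a) thus gives
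\begin{equation}\label{eq:C}
 C:=\sum_{B(k)\ge3}(B(k)-1)\bigl(e^{-|k|^2}-e^{-\sigma B(k)}\bigr)
 \le6.55\,q\eps^2 ,
\end{equation}
and every orbit makes a nonnegative contribution to $C$.

\emph{Step 1. Localization.}
Discard the terms of level one in $\Psi$, and use $f\le1$ and
$\sigma\ge S$. By Numerical Lemma~\ref{num:reference},
\[
 \Psi-\Psi_0\le C+\sum_{3\nmid B(k)}(B(k)-1)e^{-SB(k)}
 \le6.55\,q\eps^2+0.011\,qe^{-5(S-S_0)/2}.
\]
With $W_0\le1.071$, inequality~\eqref{eq:master-small} becomes
$1.2d+1.98\eps^2\le0.0118e^{-5(S-S_0)/2}$. Hence
\[
 d\le0.01,\qquad \eps\le0.078e^{-5(S-S_0)/4},\qquad
 S\eps\le0.078S_0<0.2311 .
\]
By~\eqref{eq:trace}, $\sigma-S=(S(\kappa-1)+2d/3)/y\le0.016$.
Therefore
\begin{equation}\label{eq:local}
 \sigma\eps\le0.233,\qquad \sigma(1+\eps)\le S+\tfrac14 .
\end{equation}

\emph{Step 2. A bound that is exact at $\Lambda_0$.}
Write $\Psi=\Psi'+\Psi''$ and $C=C'+C''$, where a single prime denotes
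the sum over the levels divisible by three. By~\eqref{eq:local},
$|b_i-b_j|^2\le3S+3/4$. We keep the deficit at level three and use
$f\le1$ at the other levels. Since $\lambda<0.001$,
\begin{equation}\label{eq:prime}
 \Psi'\le\Psi_0+C'-2(2-\lambda)e^{-3/4}q^2\omega
 \le\Psi_0+C'-1.888\,q^2\omega .
\end{equation}

Replacing $\lambda$ by $\lambda(\sigma)\le\lambda$ can only increase
$\Psi''$. For an orbit $\mathcal O$ of level $n$, put
$F_{\mathcal O}=\sum_ie^{-n\sigma\eta_i}f(k_i)$. Let $F_1$ be this sum
for the orbit of level one. By~\eqref{eq:lambda} at $t=\sigma$, we may
subtract $F_1$ from every $F_{\mathcal O}$, so
\begin{equation}\label{eq:orbits}
 \Psi''\le2\sum_{\mathcal O:\ n\ge4,\ 3\nmid n}
 \bigl(n-1-\lambda(\sigma)\bigr)e^{-n\sigma}(F_{\mathcal O}-F_1).
\end{equation}
On each orbit, including that of level one,
\[
 F_{\mathcal O}=\sum_if(k_i)+\bar f\sum_i(e^{-n\sigma\eta_i}-1)
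   +\sum_i(e^{-n\sigma\eta_i}-1)(f(k_i)-\bar f).
\]
The middle term is nonnegative. It can therefore be dropped from
$F_1$. Since $\bar f\le1$, the middle terms of the other orbits
contribute at most $C''$ to~\eqref{eq:orbits}.

For the last term, \eqref{eq:eta}, \eqref{eq:local} and the convexity
of the exponential give
\[
 \Bigl(\sum_i(e^{-n\sigma\eta_i}-1)^2\Bigr)^{1/2}
 \le\frac{e^{0.233n}-1}{0.233}\sqrt{\tfrac32}\,\sigma\eps .
\]
By Lemma~\ref{lem:orbit} and the Cauchy--Schwarz inequality, the last
term is at most $A_n\sigma\eps\sqrt\omega$ in absolute value, where
\begin{equation}\label{eq:An}
 A_n=5.26\,(e^{0.233n}-1)(0.82+1.42\,\ell_n).
\end{equation}
Lemma~\ref{lem:orbit} also bounds the difference of the first terms of
$F_{\mathcal O}$ and $F_1$. Summing by Numerical
Lemma~\ref{num:small}(b), and using $\sigma\ge S$, we find
\[
 \begin{aligned}
 \Psi''&\le C''+15.7e^{-4S}\omega+117Se^{-4S}\eps\sqrt\omega\\
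 &\le C''+15.7e^{-4S}\omega+e^{-3S}\omega
      +\frac{117^2}4S^2e^{-5S}\eps^2\\
 &\le C''+1.814\,q^2\omega+0.95\,q\eps^2 .
 \end{aligned}
\]
The last line is Numerical Lemma~\ref{num:small}(c). Together
with~\eqref{eq:C} and~\eqref{eq:prime}, this proves
\begin{equation}\label{eq:sharp}
 \Psi-\Psi_0\le7.5\,q\eps^2-0.07\,q^2\omega .
\end{equation}
Since $1\le W_0\le1.071$, inequality~\eqref{eq:master-small} now gives
\[
 \tfrac12|\Delta|+q(1.2d+0.96\eps^2)+0.07\,q^2\omega\le0 .
\]
Thus $\Delta=d=\eps=\omega=0$.

\emph{Step 3. Identification of the lattice.}
By~\eqref{eq:identity}, \eqref{eq:crude} and~\eqref{eq:sharp}, we have
$W\le W_0$. Theorem (M) shows that $M$ is hexagonal, with squared
minimum $T$. The quotient $K$ is hexagonal with squared minimum $S$.
Since $\omega=0$, the three shifts $c(b_i)$ are equal to one element
$c$, and $3c=0$.

The nine elements of $\frac13M/M$ are zero, the six classes $v/3$ with
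$v$ minimal in $M$, and the two deep holes. If $c=0$ or $c=v/3$, then
a minimal vector $v$ and $b_1+c$ generate a sublattice of squared
covolume $TS=\frac23T^2<|M|^2$. This contradicts the choice of $M$. So
$c$ is a deep hole. The two deep holes are exchanged by $-1$ on the
span of $M$, and Lemma~\ref{lem:reference} shows that $\Lambda$ is
congruent to $\Lambda_0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:large} and~\ref{prop:small}, the lattice in
any minimizing pair with $\alpha\ge1$ is congruent to $\LD$. The
symmetry in Lemma~\ref{lem:pair} gives the same conclusion for
$\alpha<1$. Hence the minimum of $\delta$ is zero. Every pair with
$\delta=0$ is then minimizing, which proves~\eqref{eq:minimizers}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zeta}]
The function $\theta_L-\theta_{\LD}$ is positive. It decays
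exponentially in $\alpha$ at infinity and, by~\eqref{eq:poisson},
exponentially in $1/\alpha$ at zero. The identity
\[
 \zeta_L(s)-\zeta_{\LD}(s)=\frac{\pi^s}{\Gamma(s)}
 \int_0^\infty\bigl(\theta_L(\alpha)-\theta_{\LD}(\alpha)\bigr)
 \alpha^{s-1}\,d\alpha
\]
therefore extends from $s>2$ to all $s$. This proves (1) and shows
that $\zeta_L'(0)>\zeta_{\LD}'(0)$. The height of $\R^4/L$ is
$\zeta_{L^*}'(0)+2\log2\pi$, so (2) follows on applying this to $L^*$.
For (3), use Bernstein's theorem to write $p$ as the Laplace transform
of a positive measure.
\end{proof}

\section{Appendix: Numerical Computations}\label{sec:appendix}

Throughout this section $T\ge T_0$, $S=2T/3$, $q=e^{-T}$ and
$\sigma\ge S$. We use
\[
 \begin{gathered}
 4.4428<T_0<4.4429,\qquad 2.9619<S_0<2.9620,\\
 0.011761<e^{-T_0}<0.011763,\qquad e^{-S_0}<0.05172 .
 \end{gathered}
\]
In each series the first coefficients come from~\eqref{eq:value}
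or~\eqref{eq:hex}. The remaining terms are bounded by a geometric
series, using $o(n)\le n^2$ and $r(n)\le6n$.

\begin{numlemma}[Reference sums]\label{num:reference}
One has
\[
 \Theta_0\le1+24.3q,\qquad 18q\le\mu\le18.46q,\qquad
 1\le W_0\le1.071,\qquad \lambda<0.001,
\]
and
\[
 \sum_{3\nmid n}(n-1)r(n)e^{-nS}\le18.02e^{-4S}
 \le0.011\,qe^{-5(S-S_0)/2}.
\]
\end{numlemma}

\begin{proof}
Since $\sum_{n\ge4}n^3q^{n-1}<0.00011$, we have
\[
 \frac{\Theta_0-1}{24q}\le1+q+4q^2+0.00011<1.0125,\qquad
 1\le\frac\mu{18q}\le1+2q+12q^2+0.00011<1.0254 .
\]
Also $W_0\le1+6q+7q^3$. The last series in the statement is at most
$e^{-4S}(18+73q^2)$, and $e^{-5S_0/2}<6.09\cdot10^{-4}$. Dividing this
series by $6e^{-S}$ gives $\lambda\le3.01q^2$.
\end{proof}

\begin{numlemma}[Large distortion]\label{num:large}
Let $0\le d\le1.4$ and $m\ge0.612(T-d)$.
\begin{itemize}
\item[(a)] $18e^{-4m}+\sum_{n\ge7}(n-1)r(n)e^{-2mn/3}
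\le0.05\,qe^{2.86d}$.
\item[(b)] $8e^{-0.918T}-12e^{-T}\le0.003$.
\item[(c)] $1.071\,(0.003+0.05e^{2.86d})\le0.057+0.95(e^d-1)$.
\item[(d)] For $1/5\le t\le1/2$ and $g(t)=2\sqrt{(1-t)/(1+t)}$,
\[
 18\bigl((1-t^2)^{-1/2}-1\bigr)-4.284e^{-(g(t)-1)T_0}\ge0.08 .
\]
\end{itemize}
\end{numlemma}

\begin{proof}
(a) Here $x=e^{-2m/3}<0.29$. The series is at most
\[
 x^7(72+48x^2+66x^5+144x^6+0.04)\le77x^7 .
\]
The left side of (a), divided by $q$, is therefore at most
\[
 18e^{-1.448T_0}e^{2.448d}+77e^{-1.856T_0}e^{2.856d}
 \le(0.029+0.021)e^{2.86d}.
\]

(b) The maximum over all real $T$ occurs where $e^{0.082T}=12/7.344$.
There $T>5.98$, and the value is $(12/0.918-12)e^{-T}<0.0028$.

(c) By convexity, $(e^{2.86d}-1)/(e^d-1)$ increases with $d$. At
$d=1.4$ it is less than $17.7$. Finally,
$1.071\cdot0.053<0.057$ and $1.071\cdot0.05\cdot17.7<0.95$.

(d) On this interval $g''=g\,(1-2t)/(1-t^2)^2\le1.75$. Hence
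$T_0g''<8\le2/t^2$, and the logarithm of $t^{-2}e^{-(g(t)-1)T_0}$ is
convex. The function itself is then convex, and its values at the two
endpoints are less than $1.51$ and $2.02$. So it is at most
$1.17+1.7t$. Since $(1-t^2)^{-1/2}\ge1+t^2/2+3t^4/8$, the left side of
(d) is at least
\[
 t^2(3.98-7.29t+6.75t^2)\ge2t^2\ge0.08 .\qedhere
\]
\end{proof}

\begin{numlemma}[Small distortion]\label{num:small}
Let $\varphi(t)=e^{-t}(e^{t/5}-1-t/5)$, and let $A_n$ be given
by~\eqref{eq:An}.
\begin{itemize}
\item[(a)] $\frac{25}2\sum_{n\ge3}(n-1)r(n)\varphi(n\sigma)\le6.55\,q$.
\item[(b)] With sums over the levels $n\ge4$ not divisible by three,
\[
 \begin{aligned}
 \tfrac13\sum_n(n-1)r(n)e^{-n\sigma}\cdot2.6\,\ell_n^2
   &\le15.7e^{-4\sigma},\\
 \tfrac13\sum_n(n-1)r(n)e^{-n\sigma}(A_n+A_1)&\le117e^{-4\sigma}.
 \end{aligned}
\]
\item[(c)] $15.7e^{-4S}\le0.814\,q^2$ and
$\frac14\,117^2S^2e^{-5S}\le0.95\,q$.
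\end{itemize}
\end{numlemma}

\begin{proof}
(a) For $t\ge3S_0$ and $x=t/5$,
\[
 (\log\varphi)'(t)=-1+\frac{e^x-1}{5(e^x-1-x)}
 \le-1+\frac{1.57}5<-\frac12 .
\]
Thus $\varphi(n\sigma)\le\varphi(nS_0)\,qe^{T_0}$ for $n\ge3$. The
required values are
\[
 \varphi(3S_0)<4.339\cdot10^{-4},\qquad
 \varphi(4S_0)<5.25\cdot10^{-5},\qquad
 \varphi(7S_0)<5.8\cdot10^{-8},
\]
with coefficients $12$, $18$ and $72$. Since $\varphi(t)\le e^{-4t/5}$,
the levels $n\ge9$ add less than $4\cdot10^{-7}$. The sum at $S_0$ is
therefore below $6.157\cdot10^{-3}$, and
$12.5\cdot6.157\cdot10^{-3}/0.011761<6.55$.

(b) After multiplication by $e^{4\sigma}$, both sums are nonincreasing
in $\sigma$, so we may take $\sigma=S_0$. We have $A_1<1.14$,
$A_4<18.15$ and $A_7<100$. Level four contributes $15.6$ to the first
sum and less than $115.8$ to the second. Level seven contributes less
than $0.07$ and $0.34$. The levels $n\ge13$ contribute less than
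$0.001$ to each.

(c) The first bound follows from $e^{-S}<0.05172$. For the second,
$S^2e^{-5S}/q=S^2e^{-7S/2}$ is decreasing for $S\ge S_0$, and its value
at $S_0$ is less than $2.77\cdot10^{-4}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Chiu} P. Chiu, \emph{Height of flat tori},
Proc. Amer. Math. Soc. 125 (1997), 723--730.

\bibitem{CKMRV} H. Cohn, A. Kumar, S. D. Miller, D. Radchenko and
M. Viazovska, \emph{Universal optimality of the $E_8$ and Leech
lattices and interpolation formulas}, Ann. of Math. 196 (2022),
983--1082.

\bibitem{CKS} H. Cohn, A. Kumar and A. Sch\"urmann, \emph{Ground states
and formal duality relations in the Gaussian core model},
Phys. Rev. E 80 (2009), 061116.

\bibitem{CS} J. H. Conway and N. J. A. Sloane, \emph{Sphere Packings,
Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem{Cou} R. Coulangeon, \emph{Spherical designs and zeta functions
of lattices}, Int. Math. Res. Not. (2006), Art. ID 49620.

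\bibitem{CoS} R. Coulangeon and A. Sch\"urmann, \emph{Energy
minimization, periodic sets and spherical designs},
Int. Math. Res. Not. (2012), 829--848.

\bibitem{KZ} A. Korkine and G. Zolotareff, \emph{Sur les formes
quadratiques positives quaternaires}, Math. Ann. 5 (1872), 581--583.

\bibitem{Liu} T. Liu, \emph{Optimality of the $D_4$ lattice quantizer},
arXiv:2611.00100.

\bibitem{Luo} S. Luo, \emph{The BCC lattice is the optimal 3D lattice
quantizer for all $p\ge1$}, arXiv:2611.09523.

\bibitem{LW} S. Luo and J. Wei, \emph{On Sarnak--Str\"ombergsson
conjecture}, arXiv:2609.17356.

\bibitem{Mon} H. L. Montgomery, \emph{Minimal theta functions},
Glasgow Math. J. 30 (1988), 75--85.

\bibitem{Mor} L. J. Mordell, \emph{Observation on the minimum of a
positive quadratic form in eight variables},
J. London Math. Soc. 19 (1944), 3--6.

\bibitem{NS} M. Novaga and L. Song, \emph{The isoperimetric problem for
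four-dimensional parallelohedra}, arXiv:2610.01653.

\bibitem{Ran} R. A. Rankin, \emph{On positive definite quadratic
forms}, J. London Math. Soc. 28 (1953), 309--314.

\bibitem{RS} O. Regev and N. Stephens-Davidowitz, \emph{A reverse
Minkowski theorem}, Ann. of Math. 199 (2024), 1--49.

\bibitem{SS} P. Sarnak and A. Str\"ombergsson, \emph{Minima of
Epstein's zeta function and heights of flat tori},
Invent. Math. 165 (2006), 115--151.
\end{thebibliography}

\end{document}
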